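\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ad}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\Car}{\mathsf C}
\newcommand{\cl}{\mathrm{cl}}
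\newcommand{\ov}{\overline}

\begin{document}

\begin{center}
{\bf\Large $K3$ surfaces, places of good reduction\\ and the Hasse principle}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that on a $K3$ surface with good reduction over a $p$-adic field, every zero-cycle of degree one is Brauer equivalent to a rational point in any given residue disc. The ramification index and the residue field are arbitrary; only superspecial reduction over ramified extensions of $\Q_2$ is excluded. With this exception, places of good reduction do not contribute to the Brauer--Manin obstruction to the Hasse principle on $K3$ surfaces over number fields, although they can obstruct weak approximation. In the last section we construct a simply connected threefold over $\Q$ for which the corresponding statement is false.
\end{abstract}

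\section{Introduction}

Let $L$ be a number field and $S$ a finite set of places containing the archimedean ones. Let $\V$ be a smooth projective scheme over the ring of $S$-integers, with geometrically integral fibres. Assume that its generic fibre $V$ has finitely generated, torsion-free geometric Picard group. Swinnerton-Dyer asked \cite[Question 1]{CTS} whether the Brauer--Manin set has the form
\begin{equation}\label{SD}
V(\Ad_L)^{\Br}=Z\times\prod_{v\notin S}V(L_v)
\end{equation}
with $Z$ open and closed in $\prod_{v\in S}V(L_v)$. Bright and Newton \cite[Theorem C]{BN} showed that the answer is no. If $V$ has a non-zero $2$-form, then every place of good ordinary reduction obstructs weak approximation over some finite extension of $L$. Ambrosi, Newton and Pagano \cite{ANP} treat non-ordinary reduction, and Pagano \cite{P1} gave a $K3$ example over $\Q$.

These results leave open two consequences of (\ref{SD}). Let $B_S\subset\Br(V)$ be the group of classes whose evaluation on $V(L_v)$ is constant for every $v\notin S$. (a) If $B_S$ gives no obstruction to the Hasse principle, is the same true of $\Br(V)$? (b) Does (\ref{SD}) become true when the points at places $v\notin S$ are reduced modulo $v$?

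For a $K3$ surface the positive results so far come from conditions that force evaluation to be constant. Let $p$ be the residue characteristic and $e$ the absolute ramification index of a good place. Colliot-Th\'el\`ene and Skorobogatov \cite{CTS} proved constancy for classes of order prime to $p$. It holds for all classes if $e<p-1$ (\cite[Theorem D]{BN}, see also \cite{Ie}). Pagano \cite{P2} extended this to ordinary reduction with $p-1\nmid e$, and to non-ordinary reduction with $e\leq p-1$. When evaluation is not constant, \cite{BN} gives conditions under which one class takes all possible values. Ieronymou and Skorobogatov \cite{IS} showed that classes of odd order on diagonal quartics over $\Q$ obstruct weak approximation but never the Hasse principle. To answer (a) one has to control all classes simultaneously, over residue fields that may be very small.

We answer (a) and (b) positively for $K3$ surfaces over all number fields. There is one case that we do not settle: a ramified place above $2$ at which the reduction is superspecial must be put in $S$. We also show that (a) fails for simply connected varieties in general.

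We express the value of a class at a point as an iterated residue of a symbol. The reciprocity laws on the special fibre then show that the leading variation of this value is governed by a one-dimensional coherent cohomology group. As a result all classes of Swan conductor at least $3$ are stationary on the same small part of a residue disc, and away from that part they are jointly equidistributed. The use of local symbols follows the ideas of Bloch \cite{Bl} and of Kato and Saito \cite{KS}. The passage from symbols to differential forms goes back to van der Kallen \cite{vdK}; compare Kurihara's exponential map \cite{Ku}.

The paper is organised as follows. Section 2 collects what we need from the work of Kato and of Bright and Newton. In section 3 we show that a class of conductor at least $3$ forces the model to be constant to first order (theorem \ref{first}). Section 4 contains the main local result (theorem \ref{local}), and section 5 the answers to (a) and (b) (theorem \ref{global}). The counterexample is in section 6 (theorem \ref{example}). Each of these sections opens with its main statement.

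\section{Notation and preliminaries}

In sections 2 to 4, $k$ is a finite extension of $\Q_p$ with ring of integers $\OO$, uniformiser $\pi$, ramification index $e$ and residue field $\F$ of order $q$. We write $\Tr$ for the trace from $\F$ to $\F_p$.

Let $\X/\OO$ be a smooth proper scheme whose generic fibre $X$ is a $K3$ surface. The special fibre $Y$ is then a $K3$ surface. We have $H^0(Y,\Omega^1_Y)=0$ by \cite{RS}, and hence $H^2(Y,\Omega^1_Y)=0$ by Serre duality. Let $K=k(X)$ and $F=\F(Y)$. Let $R\subset K$ be the local ring of $\X$ at the generic point $\eta$ of $Y$, and $\ord$ its valuation. An element of $R$ occurring in a differential form on $Y$ stands for its image in $F$. The Cartier operator is denoted by $\Car$.

\begin{definition}
Following Ogus \cite{Og}, we call $Y$ superspecial if the line $H^0(Y,\Omega^2_Y)$ in $H^2_{\rm dR}(Y)$ is the smallest non-zero step of the conjugate filtration. We call $\X$ exceptional if $p=2$, $e\geq2$ and $Y$ is superspecial.
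\end{definition}

For a field $M$ put $H^i(M)=H^i(M,\Q/\Z(i-1))$, with Kato's convention in positive characteristic. Thus $H^2(M)=\Br(M)$. For $\chi\in H^i(M)$ and $g\in M^*$ there is a product $\{\chi,g\}\in H^{i+1}(M)$. In characteristic $p$ there is an additive map $\Omega^{i-1}_M\to H^i(M)$, $\sigma\mapsto[\sigma]$. For $i=1$ it is the Artin--Schreier map, and $[\sigma\wedge dg/g]=\{[\sigma],g\}$. It kills exact forms, and $[\sigma]=[\Car\sigma]$ for closed $\sigma$.

We use two theorems of Kato. The first provides the reciprocity laws.

\begin{theorem}\label{complex}
Let $\X_j$ be the set of points of $\X$ whose closure has dimension $j$. The residue maps form a complex
\[
H^4(K)\to\bigoplus_{z\in\X_2}H^3(\kappa(z))\to\bigoplus_{z\in\X_1}H^2(\kappa(z))\to\bigoplus_{z\in\X_0}H^1(\kappa(z)).
\]
\end{theorem}
\begin{proof}
\cite[\S1, Proposition 1.7]{K1}.
\end{proof}

The residue at a discrete valuation $v$ factors through the henselisation. Let $\chi$ be a sum of products of an unramified character with units, and $\ov\chi$ its reduction. Then $\chi$ has residue $0$, and $\{\chi,g\}$ has residue $v(g)\ov\chi$. In residue characteristic $0$ the residue is the usual one. Throughout, $\pm$ denotes a sign that depends only on conventions.

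For a closed point $P$ on an integral curve $C\subset Y$, let
\[
r_{P,C}:H^3(F)\to H^2(\F(C))\to H^1(\F(P))=\Q/\Z
\]
be the composite of the two residues with evaluation at Frobenius. Theorem \ref{complex} and the reciprocity law for the global field $\F(C)$ give
\begin{equation}\label{rec}
\sum_{C\ni P}r_{P,C}=0\quad\text{for each }P,\qquad\sum_{P\in C}r_{P,C}=0\quad\text{for each }C.
\end{equation}
For $\A\in\Br(X)$ and $\gamma\in K_2(K)$, let $(\A,\gamma)\in H^3(F)$ be the residue of $\A\cup\gamma$ along $Y$. Along a horizontal prime divisor, the residue of $\A\cup\gamma$ is, up to sign, the product of $\A$ with the tame symbol of $\gamma$.

The second theorem concerns the filtration of $\Br(X)$ by the Swan conductor along $Y$.

\begin{theorem}\label{swan}
There is an exhaustive increasing filtration $\fil_n$, $n\geq0$, of $\Br(X)$ with the following properties.
\begin{enumerate}
\item A class in $\fil_0$ is the sum of an element of $\Br(k)$ and a class that vanishes at all closed points of $X$. The images of $\Br(k)$ and $\Br(\X)$ lie in $\fil_0$.
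\item For $n\geq1$ there is an injective homomorphism $\fil_n/\fil_{n-1}\to H^0(Y,\Omega^2_Y)$, $\A\mapsto\alpha$, which is zero unless $p\mid n$. For $z\in R$ and $g\in K^*$ we have
\begin{equation}\label{rsw}
(\A,\{1+\pi^nz,g\})=\ord(g)\,[z\alpha].
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
The filtration is defined in \cite[\S2]{K2}, and $\fil_0$ is described in \cite[Proposition 6.1]{K2}. Classes in $\fil_0$ have a residue in $H^1(Y,\Q/\Z)=H^1(\F,\Q/\Z)$, which can be removed by subtracting a constant class. Part 1 now follows from \cite[Theorem A(1)]{BN}.

For $n\geq1$, the refined Swan conductor \cite[\S\S5--6]{K2} is an injection $\A\mapsto(\alpha,\beta)$ of $\fil_n/\fil_{n-1}$ into $\Omega^2_F\oplus\Omega^1_F$. Over the henselisation of $K$ it satisfies
\[
\{\A,1+\pi^nz\}=\iota[z\alpha]+\{\iota[z\beta],\pi\},
\]
where $\iota$ lifts a product of a character and units to such a product. The forms $\alpha$ and $\beta$ are regular on $Y$ by \cite[Theorem 7.1]{K2}, and $d\beta=n\alpha$ by \cite[Lemma 2.17]{BN}. These facts are also collected in \cite[\S2]{P2}. As $Y$ has no non-zero $1$-forms, we get $\beta=0$ and $n\alpha=0$. Multiplying by $g$ and taking the residue gives (\ref{rsw}).
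\end{proof}

The conductor of $\A$ is the least $n$ with $\A\in\fil_n$. We call $\A$ wild if its conductor is positive. In that case $n\geq2$, and $n=2$ is possible only for $p=2$.

We now fix a point $P\in Y(\F)$ and a regular system of parameters $\pi,x,y$ of $\OO_{\X,P}$. Let $C_0\subset Y$ be the curve through $P$ with local equation $x=0$, and put $r=r_{P,C_0}$. Let $\omega$ be the regular $2$-form on $Y$ that equals $dx\wedge dy$ at $P$. For a wild class we write $\alpha=c_\A\omega$, with $c_\A\in\F^*$.

Near $P$ we have $\omega=h\,dx\wedge dy$ with $h(P)=1$. So $[t\omega/xy]=\{[th],x,y\}$ for $t\in\F$, and
\begin{equation}\label{res}
r\bigl([t\omega/xy]\bigr)=\pm\tfrac1p\Tr(t).
\end{equation}

\section{Wild classes and first order deformations}

Let $\E=\Omega^1_{\X/\Z}\otimes\OO_Y$. If $e=1$, then $d\pi=0$ in $\E$. If $e\geq2$, then $\OO/\pi^2$ is the ring of dual numbers over $\F$, and there is an exact sequence
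\begin{equation}\label{KS}
0\to\OO_Y\xrightarrow{\ d\pi\ }\E\to\Omega^1_Y\to0.
\end{equation}
Its class is the Kodaira--Spencer class of $\X\otimes\OO/\pi^2$. In this section we prove the following.

\begin{theorem}\label{first}
Suppose that $\Br(X)$ contains a class of conductor at least $3$.
\begin{enumerate}
\item We have $e\geq2$, and the sequence (\ref{KS}) splits.
\item If $\Br(X)$ also contains a class of conductor $2$, then $\X$ is exceptional.
\end{enumerate}
\end{theorem}

For $a,b\in R$ with $ab\in\pi R$, the Dennis--Stein symbol is $\langle a,b\rangle=\{1-ab,b\}\in K_2(K)$, with $\langle a,0\rangle=0$. Bilinearity and the Steinberg relation give
\begin{gather*}
\langle a,b\rangle=-\langle b,a\rangle,\qquad
\langle a,bc\rangle=\langle ab,c\rangle+\langle ac,b\rangle,\\
\langle a,b\rangle+\langle a',b\rangle=\langle a+a'-aa'b,b\rangle.
\end{gather*}
Applying the last relation twice we obtain
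\begin{equation}\label{DS}
\langle a,b\rangle+\langle a',b\rangle=\langle a+a',b\rangle+\Bigl\langle\frac{-aa'b}{1-(a+a')b},\,b\Bigr\rangle.
\end{equation}

\begin{lemma}\label{phi}
Let $\A$ be wild of conductor $n$. For $f,g\in R$ put $\varphi(f,g)=(\A,\langle\pi^{n-1}f,g\rangle)$. Then:
\begin{enumerate}
\item $\varphi(f,g)$ is additive in $f$ and depends only on $g$ and the image of $f$ in $F$.
\item $\varphi(f,\pi g)=-[fg\alpha]$.
\item $\varphi(f,gg')=\varphi(fg,g')+\varphi(fg',g)$.
\item $\varphi(f,g)+\varphi(f,g')-\varphi(f,g+g')$ is $0$ if $n\geq3$, and is $[f^2gg'\alpha]$ if $n=2$.
\item If $C\subset Y$ is an integral curve and $f,g\in\OO_{\X,C}$, then $\varphi(f,g)$ has residue $0$ at $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g\neq0$. By (\ref{rsw}) we have $\varphi(\pi f,g)=-\ord(g)[fg\alpha]$. This is zero, since either $\ord(g)=0$ or $g$ reduces to $0$. Now take $a,a'\in\pi^{n-1}R$ in (\ref{DS}). The first entry of the last symbol lies in $\pi^{2n-2}R\subset\pi^nR$, so this symbol pairs to zero with $\A$. This proves 1.

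Similarly $\varphi(f,\pi g)=-(1+\ord(g))[fg\alpha]=-[fg\alpha]$, which is 2. Part 3 is the second relation above.

Put $a=\pi^{n-1}f$. By antisymmetry and (\ref{DS}), the expression in 4 equals
\[
\varphi\Bigl(f,\frac{-agg'}{1-a(g+g')}\Bigr),
\]
and part 2 computes this.

In the situation of 5, the function $1-ag$ is a unit of $\OO_{\X,C}$. It restricts to $1$ on every horizontal prime divisor through $C$ on which $g$ vanishes. So $\langle a,g\rangle$ has trivial tame symbol along all horizontal prime divisors through $C$. The only other prime divisor through $C$ is $Y$, and theorem \ref{complex} gives the result.
\end{proof}

If $n\geq3$, parts 1, 3 and 4 show that there is an additive map
\begin{equation}\label{theta}
\theta_\A:\E_\eta\to H^3(F),\qquad f\,dg\mapsto\varphi(f,g).
\end{equation}
By part 2 it satisfies $\theta_\A(f\,d\pi)=-[f\alpha]$.

We want to pass from $\theta_\A$ to a character of a cohomology group. Let $\G$ be a vector bundle on $Y$, and write $\G_C$ for its stalk at the generic point of a curve $C$. The Cousin resolution \cite[Chapter IV]{Ha} gives exact sequences
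\begin{gather}
\G_\eta\to\bigoplus_{C\ni P'}\G_\eta/\G_C\to H^2_{P'}(Y,\G)\to0,\label{c1}\\
\bigoplus_C\G_\eta/\G_C\to\bigoplus_{P'}H^2_{P'}(Y,\G)\to H^2(Y,\G)\to0,\label{c2}
\end{gather}
where $P'$ denotes a closed point. Let $\cl$ be the $\F$-linear map
\[
\cl:\G_\eta\to\G_\eta/\G_{C_0}\to H^2_P(Y,\G)\to H^2(Y,\G).
\]

\begin{lemma}\label{cousin}
Let $0\to\OO_Y\xrightarrow{j}\G\to\Omega^1_Y\to0$ be an extension of vector bundles and let $c\in\F^*$. Let $\theta:\G_\eta\to H^3(F)$ be an additive map such that $\theta(j(f))=-[cf\omega]$ for all $f\in F$. Suppose that, for every curve $C$, the elements of $\theta(\G_C)$ have residue $0$ at $C$. Then:
\begin{enumerate}
\item $H^2(Y,\G)$ has dimension $1$, with basis $\tau=\cl(j(1/xy))$.
\item If $\xi\in\G_\eta$ and $\cl(\xi)=t\tau$, then $r(\theta(\xi))=\pm\frac1p\Tr(ct)$.
\item The extension splits.
\end{enumerate}
\end{lemma}
\begin{proof}
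By hypothesis $r_{P',C}\circ\theta$ is defined on $\G_\eta/\G_C$. By the first law in (\ref{rec}) and by (\ref{c1}), the map
\[
(\xi_C)_C\mapsto\sum_{C\ni P'}r_{P',C}(\theta(\xi_C))
\]
factors through $H^2_{P'}(Y,\G)$. By the second law and (\ref{c2}), the sum of these maps over all $P'$ factors through a homomorphism $\Theta:H^2(Y,\G)\to\Q/\Z$. By construction $\Theta\circ\cl=r\circ\theta$.

Formula (\ref{res}) gives $\Theta(t\tau)=\pm\frac1p\Tr(ct)$. This proves 2 and shows that $\tau\neq0$. Now consider the exact sequence
\[
H^1(Y,\Omega^1_Y)\to H^2(Y,\OO_Y)\to H^2(Y,\G)\to H^2(Y,\Omega^1_Y)=0.
\]
Since $H^2(Y,\OO_Y)$ has dimension $1$ and $\tau\neq0$, the middle map is an isomorphism. This proves 1. The first map is therefore zero. It is the cup product with the class of the extension in $H^1(Y,T_Y)$. As $\Omega^2_Y\cong\OO_Y$, Serre duality shows that this class vanishes.
\end{proof}

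\begin{proof}[Proof of theorem \ref{first}]
Let $\A$ have conductor at least $3$. By (\ref{res}) the map $f\mapsto\theta_\A(f\,d\pi)=-[f\alpha]$ is not zero. Hence $d\pi\neq0$ in $\E$, and $e\geq2$. By lemma \ref{phi}(5) we can apply lemma \ref{cousin} to (\ref{KS}) and $\theta_\A$. This proves 1.

For 2, let $\varphi$ and $\alpha$ be attached to a class of conductor $2$. Then $p=2$, and we know that $e\geq2$. It remains to show that $Y$ is superspecial.

Take $g=g'=1$ in lemma \ref{phi}(4). We have $\varphi(f,1)=0$, and $\varphi(f,2)=0$ by lemma \ref{phi}(2) since $\pi^2\mid2$. Therefore $[f\,\Car\alpha]=[f^2\alpha]=0$ for all $f\in F$. The form $\Car\alpha$ is regular, so (\ref{res}) shows that $\Car\alpha=0$. Thus there are an affine open cover $(U_i)$ of $Y$ and regular $1$-forms $\nu_i$ on $U_i$ with $d\nu_i=\alpha$. Put
\[
\varphi_i(f,g)=\varphi(f,g)+[f^2g\,dg\wedge\nu_i].
\]
The added term is additive in $f$, satisfies the identity of lemma \ref{phi}(3), and vanishes for $g=\pi$. Its failure to be additive in $g$ is
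\[
[f^2\,d(gg')\wedge\nu_i]=[f^2gg'\alpha],
\]
because $d(f^2gg'\nu_i)$ has class $0$. This cancels the term in lemma \ref{phi}(4). Hence there are additive maps
\[
\theta_i:\E_\eta\to H^3(F),\qquad f\,dg\mapsto\varphi_i(f,g),
\]
with $\theta_i(f\,d\pi)=[f\alpha]$. If $C$ meets $U_i$, then the elements of $\theta_i(\E_C)$ have residue $0$ at $C$. This follows from lemma \ref{phi}(5) and the fact that the class of a form regular at $C$ has residue $0$ there.

Put $\mu_{ij}=\Car(\nu_i-\nu_j)$. This is a cocycle with values in $\Omega^1_Y$. Since $\Car(g\,dg)=dg$, we have
\[
(\theta_i-\theta_j)(f\,dg)=[f^2g\,dg\wedge(\nu_i-\nu_j)]=[f\,dg\wedge\mu_{ij}].
\]
In other words $\theta_i=\theta_j\circ s_{ij}$, where $s_{ij}$ is the automorphism
\[
s_{ij}(\xi)=\xi+\frac{\ov\xi\wedge\mu_{ij}}{\alpha}\,d\pi
\]
of $\E$ over $U_i\cap U_j$, and $\ov\xi$ is the image of $\xi$ in $\Omega^1_Y$. Glue the bundles $\E|_{U_i}$ by the $s_{ij}$. We obtain an extension $\G$ of $\Omega^1_Y$ by $\OO_Y$. The $\theta_i$ define a single map on $\G_\eta$, which satisfies the hypotheses of lemma \ref{cousin}. So $\G$ splits.

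The classes of $\G$ and $\E$ differ by the image of the class of $(\mu_{ij})$ under the isomorphism $\Omega^1_Y\cong T_Y$ given by $\alpha$. Both extensions split, so $(\mu_{ij})$ is a coboundary.

Finally, let $\mathcal H^i$ be the cohomology sheaves of the de Rham complex of $Y$. The class of $\alpha$ in $H^2_{\rm dR}(Y)$ maps to zero in $H^0(Y,\mathcal H^2)$. Its image in the next graded piece $H^1(Y,\mathcal H^1)$ of the conjugate filtration is represented by $(\nu_i-\nu_j)$. Under the Cartier isomorphism this is the class of $(\mu_{ij})$, which is zero. So $\alpha$ lies in the smallest step, which is a line, and $Y$ is superspecial.
\end{proof}

\begin{remark}
For odd $p$ every wild class has conductor at least $3$. So if $p$ is odd, $e\geq2$ and $\X\otimes\OO/\pi^2$ is a non-trivial deformation of $Y$, then every class has constant evaluation on $X(k)$, however large $e$ is.
\end{remark}

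\section{Evaluation on a residue disc}

Let $D\subset X(k)$ be the set of points that reduce to $P$. The functions $x,y$ identify $D$ with $\pi\OO\times\pi\OO$, and we give $D$ the Haar measure. Put $\ev_\A(Q)=\inv\A(Q)$ and $\Lambda=\Br(X)/\fil_0$. The main result of this section is the following.

\begin{theorem}\label{local}
Suppose that $\X$ is not exceptional, and let $Q_0\in D$. Then the map
\[
\Phi:D\to\Hom(\Lambda,\Q/\Z),\qquad\Phi(Q)(\A)=\ev_\A(Q)-\ev_\A(Q_0)
\]
is surjective. In particular, for every zero-cycle $z$ of degree $1$ on $X$ there is a point $Q\in D$ with $\A(Q)=\A(z)$ for all $\A\in\Br(X)$.
\end{theorem}

The map $\Phi$ is well defined by theorem \ref{swan}(1). We begin by writing evaluation as a residue.

\begin{lemma}\label{evres}
For $\A\in\Br(X)$ and $Q=(a,b)\in D$ we have
\[
\ev_\A(a,b)=\pm\,r\bigl((\A,\{x-a,y-b\})\bigr).
\]
\end{lemma}
\begin{proof}
Let $H$ be the prime divisor of $\X$ through $P$ with local equation $x=a$. It is the only horizontal prime divisor through $C_0$ along which $x-a$ or $y-b$ is not a unit. The residue of $\A\cup\{x-a,y-b\}$ along $H$ is $\pm\{\A|_H,y-b\}$. By theorem \ref{complex}, the classes $(\A,\{x-a,y-b\})$ and $\{\A|_H,y-b\}$ therefore have the same residue at $C_0$, up to sign.

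The ring $\OO_{H,P}$ is regular with parameters $\pi$ and $y-b$. So $C_0$ is the only vertical curve on $H$ through $P$. The only horizontal curve through $P$ along which $y-b$ is not a unit is the section $Q$, and the residue there is $\pm\A(Q)$. Now apply theorem \ref{complex} at $P$.
\end{proof}

\begin{lemma}\label{diff}
Let $\A$ be wild of conductor $n$. For $(a,b)\in D$ and $t\in\OO$ we have
\begin{align*}
\ev_\A(a,b+\pi^{n-1}t)-\ev_\A(a,b)&=\pm\,r\bigl(\varphi(t/xy,\,x-a)\bigr),\\
\ev_\A(a+\pi^{n-1}t,b)-\ev_\A(a,b)&=\pm\,r\bigl(\varphi(t/xy,\,y-b)\bigr).
\end{align*}
In particular $\ev_\A(a,b)$ depends only on $(a,b)$ modulo $\pi^n$.
\end{lemma}
\begin{proof}
For the first line, the two symbols given by lemma \ref{evres} differ by
\[
\Bigl\{x-a,\ 1-\frac{\pi^{n-1}t}{y-b}\Bigr\}=-\Bigl\langle\frac{\pi^{n-1}t}{(x-a)(y-b)},\ x-a\Bigr\rangle.
\]
Now use lemma \ref{phi}(1). The second line is proved in the same way. For the last assertion take $t\in\pi\OO$.
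\end{proof}

For $(u,w)\in\F^2$ let $D_{u,w}\subset D$ be the set of $(a,b)$ such that $(a/\pi,b/\pi)$ reduces to $(u,w)$. Fix an injective character $\psi:\Q/\Z\to\mathbb C^*$.

\begin{proposition}\label{mean}
\begin{enumerate}
\item There is a pair $(u_0,w_0)\in\F^2$ with the following property. For every class $\A$ of conductor at least $3$ and every $(u,w)\neq(u_0,w_0)$, the mean of $\psi\circ\ev_\A$ over $D_{u,w}$ is $0$.
\item If $\A$ has conductor $2$, then the mean of $\psi\circ\ev_\A$ over $D$ has absolute value $1/q$.
\end{enumerate}
\end{proposition}
\begin{proof}
For 1 we may assume that some class has conductor at least $3$. Then $e\geq2$, and by lemma \ref{cousin} the element $\tau=\cl(d\pi/xy)$ is a basis of $H^2(Y,\E)$. Define $u_0$ and $w_0$ by
\[
\cl(dx/xy)=u_0\tau,\qquad\cl(dy/xy)=w_0\tau.
\]
This definition involves no Brauer class.

Let $\A$ have conductor $n\geq3$ and let $(a,b)\in D_{u,w}$. In $\E$ we have $d(x-a)=dx-u\,d\pi$. So for $t\in\F$ we get $\cl(t\,d(x-a)/xy)=(u_0-u)t\tau$. Let $\tilde t\in\OO$ lift $t$. Lemmas \ref{diff} and \ref{cousin}(2) give
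\[
\ev_\A(a,b+\pi^{n-1}\tilde t)-\ev_\A(a,b)=\pm\tfrac1p\Tr\bigl(c_\A(u_0-u)t\bigr).
\]
If $u\neq u_0$, choose $t$ so that this is non-zero. As $n-1\geq2$, translation by $(0,\pi^{n-1}\tilde t)$ preserves $D_{u,w}$ and its measure. It multiplies $\psi\circ\ev_\A$ by a constant different from $1$, so the mean is $0$. If $w\neq w_0$, translate the first coordinate instead.

For 2, lemma \ref{diff} shows that $\ev_\A$ has a constant value $m(u,w)$ on each $D_{u,w}$. Parts 2 and 4 of lemma \ref{phi} give $\varphi(f,x-a)=\varphi(f,x)+[uf\alpha]$. Hence, by lemma \ref{diff} and (\ref{res}),
\[
m(u,w+t)-m(u,w)=\ell(t)+\tfrac12\Tr(c_\A ut),
\]
where $\ell(t)=r(\varphi(t/xy,x))$ is additive in $t\in\F$. The trace pairing is non-degenerate, so the right hand side vanishes identically in $t$ for exactly one $u$. The sum $\sum_w\psi(m(u,w))$ has absolute value $q$ for this $u$, and is $0$ for all others. Dividing by $q^2$ gives the result.
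\end{proof}

\begin{proof}[Proof of theorem \ref{local}]
The group $\Lambda$ is torsion, $D$ is compact and each $\ev_\A$ is locally constant. So it suffices to show that every character $\chi$ of a finite subgroup $\Lambda_0\subset\Lambda$ is the restriction of some $\Phi(Q)$. Let $D'$ be $D$ or one of the $D_{u,w}$. By orthogonality of characters, the proportion of $Q\in D'$ with $\Phi(Q)|_{\Lambda_0}=\chi$ is
\begin{equation}\label{fourier}
\frac1{|\Lambda_0|}\sum_{\A\in\Lambda_0}\psi(-\chi(\A))\cdot\mathop{\rm mean}_{Q\in D'}\psi\bigl(\ev_\A(Q)-\ev_\A(Q_0)\bigr).
\end{equation}
By theorem \ref{first}(2) there are two cases.

Suppose that every wild class has conductor at least $3$. Take $D'=D_{u,w}$ with $(u,w)\neq(u_0,w_0)$. By proposition \ref{mean}(1) only $\A=0$ contributes, and (\ref{fourier}) equals $1/|\Lambda_0|$.

Suppose that every wild class has conductor $2$. Then $|\Lambda|\leq q$ by theorem \ref{swan}(2). Take $D'=D$. By proposition \ref{mean}(2) the sum in (\ref{fourier}) is at least $1-(q-1)/q>0$.

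So $\Phi$ is surjective. For the last assertion, the map $\A\mapsto\inv\A(z)-\ev_\A(Q_0)$ kills $\fil_0$ by theorem \ref{swan}(1). It is therefore equal to some $\Phi(Q)$.
\end{proof}

\begin{remark}
For odd $p$ we are always in the first case. So $\Phi$ sends the normalised measure on each of the $q^2-1$ sets $D_{u,w}$, $(u,w)\neq(u_0,w_0)$, to the Haar probability measure on $\Hom(\Lambda,\Q/\Z)$. We do not know whether theorem \ref{local} holds for exceptional $\X$.
\end{remark}

\section{$K3$ surfaces over number fields}

We return to the notation $L$, $S$, $\V$, $V$ and $B_S$ of the introduction, and write $\F_v$ for the residue field at $v$. The following theorem answers (a).

\begin{theorem}\label{global}
Let $V$ be a $K3$ surface, and suppose that $\V$ is not exceptional at any $v\notin S$. Let $(Q_v)\in V(\Ad_L)$ be orthogonal to $B_S$. Then there is a point $(Q'_v)\in V(\Ad_L)^{\Br}$ such that $Q'_v=Q_v$ for $v\in S$, and $Q'_v\equiv Q_v$ modulo $v$ for $v\notin S$. In particular
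\[
V(\Ad_L)^{\Br}\neq\emptyset\iff V(\Ad_L)^{B_S}\neq\emptyset.
\]
\end{theorem}
\begin{proof}
For $v\notin S$ put $\Lambda_v=\Br(V_{L_v})/\fil_0$. A class in $\Br(V)$ extends to the model at almost all places, so there is a homomorphism
\[
\rho:\Br(V)\to\bigoplus_{v\notin S}\Lambda_v.
\]
Its kernel lies in $B_S$ by theorem \ref{swan}(1). Hence the character $\A\mapsto-\sum_v\inv_v\A(Q_v)$ factors through the image of $\rho$. Since $\Q/\Z$ is divisible, it extends to a character $(\chi_v)$ of $\bigoplus\Lambda_v$.

For each $v\notin S$, theorem \ref{local} provides a point $Q'_v$ with the same reduction as $Q_v$ and with
\[
\inv_v\A(Q'_v)=\inv_v\A(Q_v)+\chi_v(\A)\qquad\text{for all }\A\in\Br(V).
\]
Put $Q'_v=Q_v$ for $v\in S$. Then $\sum_v\inv_v\A(Q'_v)=0$ for all $\A$.
\end{proof}

We deduce the answer to (b).

\begin{corollary}
Under the hypotheses of theorem \ref{global} on $\V$, there is an open and closed set $Z\subset\prod_{v\in S}V(L_v)$ such that the image of $V(\Ad_L)^{\Br}$ under reduction at the places outside $S$ is
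\[
Z\times\prod_{v\notin S}\V(\F_v).
\]
\end{corollary}
\begin{proof}
We may assume that $V(\Ad_L)\neq\emptyset$. By the definition of $B_S$ we have $V(\Ad_L)^{B_S}=Z\times\prod_{v\notin S}V(L_v)$ for some set $Z$. It is open and closed because $\Br(V)/\Br(L)$ is finite \cite{SZ}. Now apply Hensel's lemma and theorem \ref{global}.
\end{proof}

\section{Example of an obstruction at a prime of good reduction}

In this section we show that theorem \ref{global} does not extend to all simply connected varieties.

\begin{theorem}\label{example}
There is a smooth projective, geometrically simply connected threefold $V/\Q$ with a smooth projective model over $\Z_{(2)}$, such that
\[
V(\Ad_\Q)^{\Br}=\emptyset\qquad\text{and}\qquad V(\Ad_\Q)^{B}\neq\emptyset,
\]
where $B\subset\Br(V)$ is the group of classes with constant evaluation on $V(\Q_2)$.
\end{theorem}

We can take $2\notin S$ for this $V$. Then $B_S\subset B$, so (a) has a negative answer in general. We start from the $K3$ surface and the class found by Pagano \cite{P1}:
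\begin{gather*}
X:\ x^3y+y^3z+z^3w+w^3x+xyzw=0,\\
\A=(f/x^3,\,-z/x)\in\Br(X),\qquad f=z^3+w^2x+xyz.
\end{gather*}
The equation defines a smooth scheme over $\Z_2$. The local behaviour of $\A$ is also due to Pagano; we include the short verification. Let $P_0=(1:0:1:0)$. Let $P_1=(1:2:1:w_1)\in X(\Q_2)$, where $w_1\in2\Z_2$ is the root of $w^3+3w+10$ given by Hensel's lemma.

\begin{lemma}\label{pag}
We have $\A(P_0)=0$ and $\inv_2\A(P_1)=\frac12$. For $v\neq2$ the class $\A$ vanishes on $X(\Q_v)$.
\end{lemma}
\begin{proof}
At $P_0$ we have $f/x^3=1$. At $P_1$ the class is $(3+w_1^2,-1)$, and $3+w_1^2\equiv3$ modulo $4$.

Suppose that both entries are negative at a real point with $x=1$. Then $z>0$ and $f<0$, so $y<0$. The equation reads $y(1+y^2z)=-wf$, so $w<0$. It follows that
\[
|y|+|y|^3z+z^3|w|+|w|^3=|y|z|w|,
\]
which contradicts the inequality of arithmetic and geometric means. By continuity $\A$ vanishes on $X(\mathbb R)$.

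Let $p$ be odd. The partial derivatives show that the reduction of $X$ is smooth where $xyzw=0$. In particular it has isolated singularities and is integral. Suppose that $f=0$ at a singular point, and let $m_1,m_2,m_3,m_4,m_0$ be the values of the five monomials in the order written. Then
\[
m_1+m_2=m_3+m_4+m_0=0,\qquad 3m_1+m_4=m_1+3m_2=m_2+3m_3=-m_0.
\]
These give $m_4=5m_2$ and $10m_2=0$. So $m_4=0$, which is impossible.

Thus a $\Z_p$-point either has $x$, $z$ and $f$ units, or lies in the smooth locus of the model. In the first case the symbol is trivial. In the second case we use that $\A$ is unramified along the special fibre. It extends to the smooth locus by purity, and $\Br(\Z_p)=0$.
\end{proof}

By theorem \ref{first}(1), every class in $\Br(X_{\Q_2})$ has conductor at most $2$. By lemma \ref{diff},
\begin{equation}\label{mod4}
\text{its value at a point of $X(\Q_2)$ depends only on the point modulo $4$.}
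\end{equation}

Let $W=X\times X\times\PP^3$, in its Segre embedding over $\Z$. Let $e_0,\dots,e_3$ be the coordinate points of $\PP^3$ and put
\[
R_0=(P_0,P_0,e_0),\quad R_1=(P_1,P_0,e_1),\quad R_2=(P_0,P_1,e_2),\quad R_3=(P_1,P_1,e_3).
\]

\begin{lemma}\label{bertini}
There are forms $F_1,\dots,F_4$ with integer coefficients such that $F_1,F_2,F_3$ vanish at $R_0$ and the following hold.
\begin{enumerate}
\item $F_1,F_2,F_3$ cut out on $W$ a scheme $T$ that is smooth of relative dimension $4$ over $\Z_{(2)}$.
\item Any form over $\Z_{(2)}$ congruent to $F_4$ modulo $4$ cuts out on $T$ a scheme $\V$ that is smooth of relative dimension $3$ over $\Z_{(2)}$. The image of $\V(\Z_2)$ in $(X\times X)(\Z/4)$ consists of the reductions of $(P_1,P_0)$, $(P_0,P_1)$ and $(P_1,P_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Poonen's Bertini theorem \cite[Theorem 1.2]{Po} produces hypersurface sections over $\F_2$ that have prescribed first order behaviour at finitely many points and are smooth elsewhere. Apply it four times, starting with $W_{\F_2}$. The first three forms are required to vanish at the reductions of $R_0,\dots,R_3$, and the fourth at those of $R_1,R_2,R_3$. At these points the differential is required to be zero on the tangent space of the factor $\PP^3$, and non-zero on the tangent space of the preceding intersection. Each form is required to be non-zero at all other $\F_2$-points.

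The final intersection is smooth and has exactly three $\F_2$-points. At each of them its tangent space is that of $\PP^3$.

For each $j$ some Segre coordinate is $1$ at $R_j$ and $0$ at the other three points. Adding even multiples of powers of these coordinates, we can lift our forms to integral forms with $F_i(R_j)\equiv0$ modulo $4$ for $j\geq1$, and $F_i(R_0)=0$ for $i\leq3$. Smoothness follows from the Jacobian criterion and properness.

For $j\geq1$ the point $R_j$ gives a point of $\V(\Z/4)$. Every other point of $\V(\Z/4)$ with the same reduction differs from it by a tangent vector to $\PP^3$, so it has the same image in $X\times X$. All these points lift to $\Z_2$ by Hensel's lemma.
\end{proof}

\begin{proof}[Proof of theorem \ref{example}]
The fourfold $T_\Q$ is geometrically connected and contains $R_0$. Lefschetz pencils are Zariski dense among pencils of hypersurface sections of $T_\Q$ of degree $\deg F_4$. So we can choose one of the form $G+tG'$, with $G,G'$ integral and $G\equiv F_4$ modulo $4$. Its geometric members are connected hypersurfaces of dimension $3$ with isolated singularities. They are therefore normal, and so integral. The same holds for all members modulo almost all primes. By the Lang--Weil estimates and Hensel's lemma, there is a finite set of places $\Sigma$, containing $2$ and $\infty$, such that every member over $\Q$ has $\Q_v$-points for all $v\notin\Sigma$.

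The group $\Br(X)/\Br(\Q)$ is finite \cite{SZ}. So we can enlarge $\Sigma$ until all classes in $\Br(X)$ are constant on $X(\Q_v)$ for $v\notin\Sigma$. For $v\in\Sigma\setminus\{2\}$ we can also choose a neighbourhood $N_v$ of $R_0$ in $T(\Q_v)$ on which all classes pulled back from the two copies of $X$ are constant. Choose a smooth member of the pencil, with parameter $t_v\in\Q_v$, that meets $N_v$.

Take $t\in\Q$ close to each $t_v$ and lying in $4\Z_2$, and let $V$ be the corresponding member. By the implicit function theorem $V(\Q_v)$ meets $N_v$. Lemma \ref{bertini} applies to $V$, so $V$ is smooth and has good reduction at $2$. It is geometrically simply connected by the Lefschetz theorem.

Let $p_1,p_2:V\to X$ be the projections. By lemma \ref{pag}, both $p_1^*\A$ and $p_2^*\A$ vanish on $V(\Q_v)$ for $v\neq2$. By (\ref{mod4}) and lemma \ref{bertini}, their pair of invariants on $V(\Q_2)$ takes only the values $(\frac12,0)$, $(0,\frac12)$ and $(\frac12,\frac12)$. Hence $V(\Ad_\Q)^{\Br}=\emptyset$.

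Next we describe $\Br(V)$. By the weak Lefschetz theorem, the map $H^i(\ov W,\mu_n)\to H^i(\ov V,\mu_n)$ is an isomorphism for $i\leq2$. So $H^2(W_\Q,\mu_n)\cong H^2(V,\mu_n)$, and the Kummer sequence shows that $\Br(W_\Q)\to\Br(V)$ is onto. The three factors of $W_\Q$ have rational points and are geometrically simply connected. By the K\"unneth formula and the Hochschild--Serre spectral sequence, $H^2(W_\Q,\mu_n)$ is generated by classes pulled back from the factors. Thus every element of $\Br(V)$ is, up to a constant class, of the form
\[
b=p_1^*b_1+p_2^*b_2,\qquad b_i\in\Br(X),\quad b_i(P_0)=0.
\]
By (\ref{mod4}) and lemma \ref{bertini}, the values of $b$ on $V(\Q_2)$ are $b_1(P_1)$, $b_2(P_1)$ and $b_1(P_1)+b_2(P_1)$. If $b\in B$ these are equal, so they are all zero.

Now take an adelic point of $V$ whose component at $v$ lies in $N_v$ for all $v\in\Sigma\setminus\{2\}$. Every such $b\in B$ vanishes at each of its components. Therefore $V(\Ad_\Q)^B\neq\emptyset$.
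\end{proof}

\end{document}
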